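\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Last}{\operatorname{Last}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\mto}{\multimap}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Katok's entropy conjecture in dimensions three and four]{Sampled dynamics approach to Katok's entropy conjecture in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katok conjectured that on a closed manifold covered by Euclidean space the topological entropy of every continuous self-map is at least the logarithm of its spectral radius in homology.
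The conjecture is proved in dimension three and disproved in dimension four.
In dimension three, the size of the homology class of an iterated torus is bounded by the number of bins visited by a finite sample of orbits.
This also yields Shub's entropy conjecture for $C^1$ maps of closed orientable $3$-manifolds without nonseparating spheres.
In dimension four, a multivalued map with convex values and no continuous selector is used to build a piecewise linear map with zero entropy and exponential growth in second homology.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Topological entropy is defined through finite data. It is the growth rate of the number of orbits that one has to record in order to know a map to a given precision.
It is natural to ask whether a map can act on homology in a more complicated way than such a record reveals.
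For a continuous self-map $f$ of a compact polyhedron $M$, let $h(f)$ be its topological entropy, let $\rho_k(f)$ be the spectral radius of $f_*$ on $H_k(M;\RR)$, and let $\rho(f):=\max_k\rho_k(f)$.
The question is whether
\begin{equation}\label{eq:EC}
h(f)\geq\log\rho(f).
\end{equation}

Shub \cite{Sh} conjectured \eqref{eq:EC} for $C^1$ maps of closed manifolds, and Yomdin \cite{Y} proved it for $C^\infty$ maps.
Manning \cite{Ma} proved that $h(f)\geq\log\rho_1(f)$ for all continuous maps. By duality this gives \eqref{eq:EC} for homeomorphisms in dimension at most three.
Misiurewicz and Przytycki \cite{MiP1} proved the corresponding bound for the degree of a $C^1$ map.
The intermediate homology groups behave differently: a noninvertible $C^1$ counterexample, on a product of a circle and several $2$-spheres, has recently been announced \cite{OAI}.

In 1977 Katok \cite{Ka} proposed to replace the smoothness of the map by a condition on the manifold.
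He conjectured that \emph{\eqref{eq:EC} holds for every continuous self-map of a closed manifold whose universal cover is homeomorphic to $\RR^n$}.
This is known for tori \cite{MiP2}, and the case $n\leq2$ follows from the results quoted so far.
Marzantowicz and Przytycki proved it for nilmanifolds and infra-nilmanifolds \cite{MaP1,MaP2}, and asked whether \eqref{eq:EC} holds on all compact aspherical manifolds and finite aspherical complexes.
Further results for infra-solvmanifolds of type (R) are in \cite{FL}.
These arguments compare the map with an affine model, which a general aspherical $3$-manifold does not have.
In this paper we decide the conjecture in dimensions three and four.

A standard example shows where the difficulty lies.
The map
\begin{equation}\label{eq:sphere}
z\longmapsto 2z^2/|z|
\end{equation}
of the Riemann sphere has degree two. Its only nonwandering points are $0$ and $\infty$, so its entropy is zero.
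If the sphere is divided into bins, the $n$th iterate covers each bin $2^n$ times.
A sample of orbits tells us which bins are visited, but it does not see this multiplicity.
On a circle nothing is lost, because in the universal cover a map of degree $2^n$ has to visit at least $2^n$ different bins.
The issue in Katok's conjecture is whether a contractible universal cover always turns multiplicities into distinct bins.

Our terminology comes from the work of Batko, Mischaikow, Mrozek and Przybylski on time series \cite{BMMP}.
They extract a map in homology from binned data, with no control of the Lipschitz constant.
Their \emph{sunflower enclosure} assigns to a point, up to rounding to the grid, the convex hull of the values recorded in the bins containing it.
This multivalued map need not have a continuous selector. Continuous maps are found near its graph instead, and are studied through the Conley index.
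Our arguments resemble this approach in two ways.
In dimension three, we bin a sample of orbits and show that the visited bins already bound the action on homology.
In dimension four, we prescribe the data, form their sunflower enclosure, and take a continuous map near its graph as the main part of a counterexample.

Our results are the following.

\begin{thm}\label{thm:three}
Let $M$ be a compact connected aspherical $3$-manifold, possibly nonorientable and possibly with boundary.
Then $h(f)\geq\log\rho(f)$ for every continuous map $f\colon M\to M$.
In particular, Katok's conjecture holds in dimension three.
\end{thm}

The main case is second homology, for which we obtain an exact criterion.

\begin{thm}\label{thm:H2}
For a closed connected orientable $3$-manifold $M$ the following are equivalent:
\begin{itemize}
\item[(i)] every smoothly embedded $2$-sphere separates $M$,
\item[(ii)] $h(f)\geq\log\rho_2(f)$ for every continuous map $f\colon M\to M$.
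\end{itemize}
If they hold, then every $C^1$ self-map of $M$ satisfies \eqref{eq:EC}.
\end{thm}

\begin{thm}\label{thm:four}
There are a closed smooth $4$-manifold $M$, whose universal cover is homeomorphic to $\RR^4$, and a piecewise linear map $f\colon M\to M$ such that
\[
h(f)=0\qquad\text{and}\qquad\rho_2(f)\geq\frac{1+\sqrt5}{2}.
\]
A map with the same properties exists on a compact aspherical polyhedron of dimension two.
\end{thm}

Thus four is the least dimension in which Katok's conjecture fails.
For finite aspherical complexes the least dimension is two, since Manning's inequality also holds for graphs.

Several earlier ideas enter the proofs.
Estimating entropy by the spread of lifted orbits goes back to \cite{Ma,MiP2}.
The reduction of second homology to tori rests on theorems of Thurston \cite{Th} and Gabai \cite{Ga}.
The polyhedron in Theorem~\ref{thm:four} is built from a level set, in the manner of Bestvina and Brady \cite{BB}, in a classifying space of a graph-wreath product (cf.\ \cite{KM}).
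It has a repelling fixed point modelled on \eqref{eq:sphere}.
We pass to a closed manifold by the reflection trick of Davis \cite{D83}.
That trick was invented to produce manifolds which are \emph{not} covered by Euclidean space, so a separate argument is needed to identify the universal cover with $\RR^4$.

Some questions remain.
The map of the $4$-manifold has degree zero, and we do not decide \eqref{eq:EC} for homeomorphisms of aspherical $4$-manifolds.
Nor do we decide Shub's conjecture for $C^1$ maps of $3$-manifolds that contain a nonseparating sphere.

The paper is organized as follows.
Section~\ref{sec:preliminary} lists the known results that we use.
Sections~\ref{sec:sampling} and~\ref{sec:bins} compare the number of visited bins with entropy and with homology, respectively.
The remaining construction is independent of these two sections.
Section~\ref{sec:enclosure} introduces the sunflower enclosure, and Section~\ref{sec:polyhedron} the two-dimensional example.
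Sections~\ref{sec:collapse} and~\ref{sec:thick} place this example in a manifold covered by $\RR^4$.
The three theorems are proved in Section~\ref{sec:proofs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:preliminary}

We write $\TT:=\RR/\ZZ$ and abbreviate piecewise linear to PL. For regular neighborhoods and general position we refer to \cite{RS}.
Homology has real coefficients unless others are indicated.

Let $f$ be a continuous self-map of a compact metric space.
A set is \emph{$(n,\eps)$-separated} if any two of its points satisfy $d(f^jx,f^jy)>\eps$ for some $0\leq j\leq n$.
If $\sep(n,\eps)$ is the largest cardinality of such a set, then
\[
h(f)=\sup_{\eps>0}\,\limsup_{n\to\infty}\frac1n\log\sep(n,\eps).
\]
Entropy is additive under products and does not increase under restriction to a closed invariant set. It is unchanged by such a restriction if the set contains all nonwandering points \cite{Wal}.
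By Bowen's inequality \cite[Theorem 17]{Bo}, a map has the same entropy as a factor of it if the fibers are finite, or if each fiber is mapped isometrically.

\begin{prop}\label{prop:retract}
Let $q\colon M\to X$ be a retraction of a compact polyhedron onto a subpolyhedron, let $f\colon X\to X$ be continuous, and let $g:=f\circ q\colon M\to M$.
Then $h(g)=h(f)$ and $\rho_k(g)\geq\rho_k(f)$ for all $k$.
\end{prop}
\begin{proof}
The nonwandering points of $g$ lie in $X$, where $g=f$.
The inclusion $X\subset M$ is injective in homology and intertwines $f_*$ with $g_*$.
\end{proof}

The \emph{Gromov seminorm} of a real homology class is the infimum of the $\ell^1$-norms of the singular cycles representing it. Continuous maps do not increase it.
On the second homology of a closed oriented $3$-manifold it is twice the Thurston seminorm \cite[Corollary 6.18]{Ga}. Together with \cite[Theorem 1]{Th} this gives the following.

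\begin{thm}[Thurston, Gabai]\label{thm:TG}
Let $M$ be a closed oriented $3$-manifold. The subspace of $H_2(M)$ on which the Gromov seminorm vanishes is spanned by classes of embedded spheres and tori.
\end{thm}

We need two more facts about $3$-manifolds (see \cite{AFW}).
A closed connected orientable $3$-manifold is a connected sum of aspherical manifolds, manifolds with finite fundamental group, and copies of $S^2\times S^1$.
Its fundamental group is residually finite, by Hempel's theorem \cite{He} and geometrization.

Let $L$ be a locally finite simplicial complex which is \emph{flag}, that is, pairwise adjacent vertices always span a simplex.
We identify a simplex with its set of vertices.
For a vertex $v$, let $D_v$ be the closed star of $v$ in the barycentric subdivision of $L$. For a point $x$ of $L$, the set
\[
\sigma(x):=\{v\mid x\in D_v\}
\]
is a simplex. If $\sigma$ is a simplex, then $\bigcup_{v\in\sigma}D_v$ is a regular neighborhood of it.

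The \emph{right-angled Artin group} of $L$ is generated by the vertices, with the relations that adjacent vertices commute.
It is the fundamental group of the \emph{Salvetti complex}, the union of the coordinate tori $\TT^\sigma$ over all simplices $\sigma$.
This complex is aspherical. For finite $L$ see \cite{Ch}; the general case follows by exhausting $L$ with finite full subcomplexes.
Adding the relations $v^2=1$ gives the \emph{right-angled Coxeter group}.
In either group, let $|g|$ be the word length, and let $\Last(g)$ be the set of vertices $v$ such that some shortest word for $g$ ends with $v^{\pm1}$.
By the normal form theorem for graph products (see \cite{HM}), $\Last(g)$ is a simplex for $g\neq1$, and
\begin{equation}\label{eq:length}
|gk|=|g|+|k|\quad\text{if $k\in\langle\sigma\rangle$ for a simplex $\sigma$ disjoint from $\Last(g)$.}
\end{equation}

\begin{thm}[Davis \cite{D83}, {\cite[Section 11.1]{D08}}]\label{thm:davis}
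Let $N$ be a compact connected aspherical PL manifold, and let $L$ be a flag PL triangulation of $\partial N\neq\emptyset$ with vertex set $V$. Set
\[
M:=\bigl((\ZZ/2)^V\times N\bigr)/\!\sim,\qquad (w,x)\sim(wv,x)\ \text{ for }x\in D_v.
\]
Then $M$ is a closed aspherical PL manifold, and the second coordinate is a PL retraction of $M$ onto $N=\{1\}\times N$.
The universal cover of $M$ is given by the same formula, with $N$ replaced by its universal cover $\tilde N$, and $(\ZZ/2)^V$ by the right-angled Coxeter group of the lifted triangulation of $\partial\tilde N$.
\end{thm}

An edge of a triangulated $2$-dimensional polyhedron is \emph{free} if it lies in exactly one triangle.

\begin{defn}
A nonempty compact polyhedron is {\em unbordered} if it is a union of triangles and has no free edge.
A $2$-dimensional polyhedron is {\em thin} if it has no unbordered subpolyhedron.
\end{defn}

Neither property depends on the triangulation.
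Every finite subcomplex of a thin polyhedron collapses to a graph: one removes triangles through free edges until none is left.
For universal covers this condition is known as diagrammatic reducibility \cite{CT}.
We will use the following observation several times.
Suppose that an open subset $O$ of a $2$-dimensional polyhedron is a connected surface, and that $C$ is a finite union of triangles with no free edge meeting $O$. Then either $O\subset C$ or $O\cap C=\emptyset$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sampling the iterates of a map}\label{sec:sampling}

Let $M$ and $N$ be closed connected smooth manifolds, with universal covers $\tilde M$ and $\tilde N$, and fix a triangulation of $N$.
In this section and the next, a \emph{bin} is a closed top-dimensional simplex of a covering space of $N$.
We denote by $\beta(C)$ the number of bins that meet a compact set $C$.

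\begin{prop}\label{prop:sample}
Let $f\colon M\to M$ and $\pi\colon M\to N$ be continuous maps, with lifts $\tilde f$ and $\tilde\pi$ to the universal covers.
For every nonempty compact $C\subset\tilde M$,
\[
\limsup_{n\to\infty}\frac1n\log\beta\bigl(\tilde\pi\tilde f^n(C)\bigr)\leq h(f).
\]
\end{prop}
\begin{proof}
Choose Riemannian metrics on $M$ and $N$ and lift them.
The maps $\tilde f$ and $\tilde\pi$ are uniformly continuous, because they are equivariant and $M$ is compact.
Take $\delta>0$ such that the projection $x\mapsto\bar x$ from $\tilde M$ to $M$ preserves all distances not exceeding $\delta$.
Take $\eps\in(0,\delta]$ such that
\[
d(x,y)\leq\eps\quad\Longrightarrow\quad d(\tilde fx,\tilde fy)\leq\delta\ \text{ and }\ d(\tilde\pi x,\tilde\pi y)\leq1.
\]
Divide $C$ into $m$ sets of diameter at most $\eps$. Each of them projects injectively to $M$.
In each choose a maximal subset with $(n,\eps)$-separated projection.
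The union $S_n$ of these subsets is our sample. It has at most $m\sep(n,\eps)$ points.

Let $x\in C$. By maximality there is a $y\in S_n$ with $d(x,y)\leq\eps$ and $d(f^j\bar x,f^j\bar y)\leq\eps$ for $0\leq j\leq n$.
Suppose that $d(\tilde f^jx,\tilde f^jy)\leq\eps$ for some $j<n$.
Then $d(\tilde f^{j+1}x,\tilde f^{j+1}y)\leq\delta$. This distance therefore equals the distance between the projections, which is at most $\eps$.
By induction $d(\tilde f^nx,\tilde f^ny)\leq\eps$.

Hence $\tilde\pi\tilde f^n(C)$ is covered by the closed unit balls about the points of $\tilde\pi\tilde f^n(S_n)$.
There is a constant $m'$ such that every closed unit ball in $\tilde N$ meets at most $m'$ bins.
Thus $\beta(\tilde\pi\tilde f^n(C))\leq mm'\sep(n,\eps)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounding homology classes via bins}\label{sec:bins}

Throughout this section $N$ is a closed connected oriented aspherical manifold with a fixed triangulation. Its fundamental group $G$ is torsion-free.
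For $\xi\in H_2(N)$, let $|\xi|$ be the least $\ell^1$-norm of a real simplicial cycle representing $\xi$. This is a norm on $H_2(N)$.

The next theorem says that a torus in an aspherical $3$-manifold cannot hide its homology class in multiplicities.

\begin{thm}\label{thm:torus}
Assume $\dim N=3$. Let $g\colon\TT^2\to N$ be continuous and let $\tilde g\colon\RR^2\to\tilde N$ be a lift. Then
\[
|g_*[\TT^2]|\leq4\,\beta\bigl(\tilde g([0,1]^2)\bigr).
\]
\end{thm}

We first prove a lemma. Its last step is the usual decomposition of a boundary of codimension one into level sets.

\begin{lem}\label{lem:level}
Let $Q$ be an oriented triangulated $3$-manifold without boundary which is homotopy equivalent to $\TT^2$.
Let $z$ be an integral simplicial cycle representing a generator $\zeta$ of $H_2(Q;\ZZ)\cong\ZZ$.
Then some nonzero integer multiple of $\zeta$ is represented by a cycle with coefficients in $\{0,\pm1\}$ whose support lies in the support of $z$.
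\end{lem}
\begin{proof}
Let $\alpha\in H^1_c(Q;\ZZ)$ be the Poincar\'e dual of $\zeta$, and let $\bar\alpha$ be its image in $H^1(Q;\ZZ)$.
For every $\omega\in H^1(Q;\ZZ)$,
\[
\langle\bar\alpha\smile\omega,\zeta\rangle=\pm\langle\alpha\smile\alpha\smile\omega,[Q]\rangle=0,
\]
because $2\,\alpha\smile\alpha=0$.
The cup product pairing on $H^1(\TT^2;\ZZ)$ is nondegenerate, so $\bar\alpha=0$.
Duality identifies $H^1(Q;\ZZ)$ with the second homology of locally finite chains.
Therefore $z=\partial\sum_\Delta c(\Delta)\Delta$ for some integers $c(\Delta)$, where $\Delta$ runs over all positively oriented tetrahedra.

For $j\in\ZZ$ set
\[
z_j:=\partial\sum_{c(\Delta)\geq j}\Delta .
\]
An oriented triangle lies in two tetrahedra $\Delta_+$ and $\Delta_-$, and its coefficient in $z$ is $c(\Delta_+)-c(\Delta_-)$.
Its coefficient in $z_j$ is $\mathbf 1_{c(\Delta_+)\geq j}-\mathbf 1_{c(\Delta_-)\geq j}$.
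Hence each $z_j$ is a cycle with coefficients in $\{0,\pm1\}$, supported in the support of $z$.
Only finitely many $z_j$ are nonzero, and their sum is $z$.
So at least one of them has a nonzero class in $H_2(Q;\ZZ)=\ZZ\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
The map $\tilde g$ is equivariant with respect to a homomorphism $\ZZ^2\to G$. Let $H$ be its image, a free abelian group of rank at most two.
The manifold $Q:=\tilde N/H$ is aspherical, and $\tilde g$ descends to a lift $g'\colon\TT^2\to Q$ of $g$.
If $H$ has rank at most one, then $H_2(Q)=0$ and $g_*[\TT^2]=0$.

Otherwise $g'$ is an isomorphism on fundamental groups, hence a homotopy equivalence.
Every bin of $Q$ that meets $g'(\TT^2)$ has a lift that meets $\tilde g([0,1]^2)$.
The union of these bins of $Q$ is therefore a subcomplex with at most $4\beta(\tilde g([0,1]^2))$ triangles, and it carries an integral simplicial cycle representing $g'_*[\TT^2]$.
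Apply Lemma~\ref{lem:level} and project the resulting cycle to $N$.
We obtain a cycle of $\ell^1$-norm at most $4\beta(\tilde g([0,1]^2))$ which represents a nonzero integer multiple of $g_*[\TT^2]$.
\end{proof}

For the top homology we use a lemma of Hirshon \cite{Hi} (cf.\ \cite{Wa} for $3$-manifolds). We include its short proof.

\begin{lem}\label{lem:hirshon}
Let $\Gamma$ be a finitely generated, torsion-free, residually finite group.
An endomorphism $\varphi$ of $\Gamma$ whose image has finite index is injective.
\end{lem}
\begin{proof}
Put $\Gamma_n:=\varphi^n(\Gamma)$.
The map $\varphi$ induces surjections $\Gamma_n/\Gamma_{n+1}\to\Gamma_{n+1}/\Gamma_{n+2}$ of finite sets of cosets. They are bijections for all $n$ from some $m$ on.
Hence every $\gamma\in\Gamma_m\cap\ker\varphi$ lies in all the groups $\Gamma_n$.

Let $\Gamma^{(k)}$ be the intersection of all subgroups of index at most $k$. It is normal, has finite index, and is mapped into itself by every endomorphism.
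The endomorphism induced on the finite group $\Gamma/\Gamma^{(k)}$ is injective on the intersection of the images of its iterates.
Thus $\gamma\in\Gamma^{(k)}$ for all $k$, and $\gamma=1$.
Since $\Gamma_m$ has finite index, $\ker\varphi$ is finite, and so it is trivial.
\end{proof}

\begin{prop}\label{prop:degree}
If $N$ is smooth and $G$ is residually finite, then $|\deg f|\leq e^{h(f)}$ for every continuous $f\colon N\to N$.
\end{prop}
\begin{proof}
Assume $\deg f\neq0$. Choose a lift $\tilde f$ and define $\varphi\colon G\to G$ by $\tilde f(\gamma x)=\varphi(\gamma)\tilde f(x)$.
The image of $\varphi$ has finite index, since otherwise $f$ would factor through a noncompact connected covering of $N$.
By Lemma~\ref{lem:hirshon}, $\varphi$ is injective.
Hence $\tilde f^n$ descends to a homotopy equivalence $N\to\tilde N/\varphi^n(G)$ of closed oriented manifolds.
This map has degree $\pm1$. Consequently it is onto, and $\tilde N/\varphi^n(G)$ covers $N$ with $|\deg f|^n$ sheets.
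If $C\subset\tilde N$ is a compact set projecting onto $N$, it follows that $\beta(\tilde f^n(C))\geq|\deg f|^n$.
Now apply Proposition~\ref{prop:sample} with $\pi=\id$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A sunflower enclosure and its approximation}\label{sec:enclosure}

We turn to the counterexample.
Let $K$ be the $2$-complex of the presentation
\[
\langle a,b,t\mid tat^{-1}=ab,\ tbt^{-1}=a\rangle ,
\]
and let $W\subset K$ be the wedge of the loops $a$ and $b$.
Let $\psi\colon W\to W$ be a PL map with $a\mapsto ab$ and $b\mapsto a$.
The number $\phi:=(1+\sqrt5)/2$ is an eigenvalue of $\psi_*$ on $H_1(W)$.

Fix a triangulation of $K$ in which the closed cells are subcomplexes, and call it \emph{coarse}.
As a simplicial complex, $K$ will carry the barycentric subdivision of the coarse triangulation. Then $K$ and its coverings are flag complexes.
Let $V$ be the vertex set of $K$. We identify $K$ with the cubical set
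\[
\{x\in[0,1]^V\mid\supp x\text{ is a simplex of }K,\ \textstyle\max_vx_v=1\}
\]
by sending the barycenter of each simplex to its indicator vector and extending linearly over the barycentric subdivision of $K$.
Then $D_v=\{x\in K\mid x_v=1\}$. From now on the sets $D_v$ play the role of bins.

Choose a PL map $p\colon K\to\TT$ which vanishes on $W$ and has degree one on the loop $t$.
The map $x\mapsto(\min\{2x_v,1\})_v$ preserves every simplex of $K$ and is homotopic to the identity.
After composing with it, we may assume that
\begin{equation}\label{eq:p}
p(x)\text{ depends only on the numbers }\min\{x_v,\tfrac12\},\quad v\in V.
\end{equation}
Consider the infinite cyclic covering
\[
\tilde K:=\{(x,c)\in K\times\RR\mid p(x)=c\bmod1\},
\]
and put $\tilde p(x,c):=c$ and $W_n:=W\times\{n\}$ for $n\in\ZZ$.

\begin{lem}\label{lem:K}
The covering $\tilde K$ has the following properties:
\begin{itemize}
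\item[(i)] the maps $x\mapsto(x,1)$ and $x\mapsto(\psi(x),0)$ from $W$ to $\tilde K$ are homotopic,
\item[(ii)] the inclusion $W_0\subset\tilde K$ is a homotopy equivalence,
\item[(iii)] $\tilde K\cup\Cone(W_n)$ is thin for every $n\in\ZZ$.
\end{itemize}
\end{lem}
\begin{proof}
The complex $\tilde K$ has loops $a_n,b_n$ forming $W_n$, and edges $t_n$ from $W_n$ to $W_{n+1}$. Its $2$-cells $R_n$ and $R_n'$ are attached along
\[
t_na_{n+1}t_n^{-1}b_n^{-1}a_n^{-1}\qquad\text{and}\qquad t_nb_{n+1}t_n^{-1}a_n^{-1}.
\]
The cells $R_0$ and $R_0'$ provide the homotopy in (i).

Consider the finite subcomplex between $W_m$ and $W_n$, where $m\leq0\leq n$.
If $n>0$, we collapse $R_{n-1}$ through $a_n$, then $R'_{n-1}$ through $b_n$, and then the edge $t_{n-1}$.
If $m<0$, we collapse $R_m$ through $b_m$, then $R'_m$ through $a_m$, and then the edge $t_m$.
Each $2$-cell is collapsed through an edge that occurs exactly once in the boundary words of the cells still present.
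Repeating these steps we reach $W_0$, which proves (ii).

In (iii) we may take $n=0$, by a deck transformation.
An unbordered subpolyhedron is a finite union of closed $2$-cells.
The collapses above do not use $a_0$ or $b_0$, so they exclude the cells $R_j$ and $R_j'$ one after another.
The two cells of the cone are then excluded by the edges $a_0$ and $b_0$.
\end{proof}

In the bin $D_v$ we record a single datum, the basis vector $e_v\in\RR^V$.
The sunflower enclosure of these data, without the rounding used in \cite{BMMP}, is
\[
U\colon K\mto\RR^V,\qquad U(x):=\conv\{e_v\mid x\in D_v\}.
\]
It is upper semicontinuous and has convex values.
It has no continuous selector, since a selector would equal $e_v$ on a dense subset of $D_v$, and adjacent bins intersect.
As in \cite[Section 5]{BMMP}, we select from a horizontal enlargement of $U$ instead.

Fix $\eps\in(0,\frac14]$.
Let $\eta\colon[0,1]\to[0,1]$ be the continuous map which is the identity on $[0,1-2\eps]$, equals $1$ on $[1-\eps,1]$, and is affine in between.
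Define $r\colon K\to K$ by $r(x)_v:=\eta(x_v)$, and put $r_\lambda:=(1-\lambda)\id+\lambda r$ for $\lambda\in[0,1]$.
Each $r_\lambda$ maps every simplex and every bin into itself, and $p\circ r_\lambda=p$ by \eqref{eq:p}.

Let $u=(u_v)_{v\in V}$ be a PL partition of unity on $K$ such that $u_v(x)=0$ unless $x_v>1-\eps$. Then
\begin{equation}\label{eq:approx}
u(x)\in U(r(x))\quad\text{for all }x\in K.
\end{equation}
Since $r$ moves points by at most $\eps$ in the max-norm, the graph of $u$ lies within $\eps$ of the graph of $U$.

We regard $U(x)$ as a set of velocities on the torus $\TT^{\sigma(x)}$. These tori form the compact polyhedron
\[
E:=\{(x,\theta)\in K\times\TT^V\mid\theta_v=0\text{ whenever }x\notin D_v\}.
\]
Define $\chi\colon E\to\TT$ and, for $c\in\RR$, maps $\Phi_c\colon E\to E$ by
\[
\chi(x,\theta):=p(x)+\sum_{v\in V}\theta_v,\qquad\Phi_c(x,\theta):=\bigl(r(x),\,\theta-c\,u(x)\bigr).
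\]
By \eqref{eq:approx}, $\Phi_c$ does take values in $E$, and $\chi\circ\Phi_c=\chi-c$. Set
\[
Y:=\chi^{-1}(0),\qquad\tau:=\Phi_1|_Y\colon Y\to Y.
\]
The points of $K$ lying in exactly $k$ bins form a set of dimension at most $3-k$, and the fiber of $Y$ over such a point is a torus of dimension $k-1$.
Thus $Y$ is a compact connected polyhedron of dimension two. The map $\tau$ is PL.

\begin{prop}\label{prop:tau}
We have $h(\tau)=0$, and the only eigenvalue of $\tau_*$ on $H_*(Y)$ is $1$.
\end{prop}
\begin{proof}
All nonwandering points of $\eta$ are fixed, so $h(\eta)=0$.
The map $r$ is a restriction of a product of copies of $\eta$, so $h(r)=0$.
Finally, $r$ is a factor of $\tau$, and $\tau$ acts on each fiber by a translation. Hence $h(\tau)=0$.

The subpolyhedra $Y_v:=\{(x,\theta)\in Y\mid x\in D_v\}$ cover $Y$, and $\tau$ maps each into itself.
On $Y_v$ the homotopy
\[
(x,\theta)\longmapsto\bigl(r(x),\,\theta-(1-\lambda)u(x)-\lambda e_v\bigr)
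\]
stays in $Y$, because $U(r(x))$ is convex and contains $e_v$.
It joins $\tau$ to the map $(r(x),\theta)$, which is joined to the identity by $(r_\lambda(x),\theta)$.
Both homotopies preserve $Y_v\cap Y_w$ for every $w$.

Enumerate the vertices and put $Y^j:=Y_{v_1}\cup\dots\cup Y_{v_j}$.
We have shown that $\tau_*$ is the identity on the homology of $Y_{v_j}$ and of $Y_{v_j}\cap Y^{j-1}$.
In an exact sequence of finite-dimensional spaces with compatible endomorphisms, each eigenvalue on a term is an eigenvalue on one of its two neighbors.
The assertion follows by induction on $j$ from the Mayer--Vietoris sequence.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An aspherical polyhedron and its index map}\label{sec:polyhedron}

Since $p$ vanishes on $W$, the map $x\mapsto(x,0)$ embeds $W$ in $Y$. Set
\[
X:=Y\cup\Cone(W).
\]
This is a compact connected polyhedron of dimension two. In this section we prove the following theorem.

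\begin{thm}\label{thm:X}
The polyhedron $X$ is aspherical. There is a PL map $f\colon X\to X$ such that $h(f)=0$ and $\phi$ is an eigenvalue of $f_*$ on $H_2(X)$.
\end{thm}

Two lemmas are needed. Consider the covering
\[
\hat E:=\{(e,c)\in E\times\RR\mid\chi(e)=c\bmod1\}.
\]
It contains $Y$ as $Y\times\{0\}$, and it contains $\tilde K$ as the set of points $((x,0),c)$. Under these identifications $W\subset Y$ is $W_0\subset\tilde K$.

\begin{lem}\label{lem:Ehat}
The inclusion $Y\subset\hat E$ is a homotopy equivalence. The maps $\tau|_W$ and $\psi$ are homotopic as maps from $W$ to $Y$.
\end{lem}
\begin{proof}
Define $q\colon\hat E\to Y$ by $q(e,c):=\Phi_c(e)$.
On $Y$ we have $q(x,\theta)=(r(x),\theta)$, which is homotopic to the identity through $(r_\lambda(x),\theta)$.
As a self-map of $\hat E$, the map $q$ is homotopic to $(\Phi_0(e),c)$ through $(\Phi_{\lambda c}(e),(1-\lambda)c)$, and then to the identity by means of $r_\lambda$.
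So $q$ is a homotopy inverse of the inclusion.

Composing the homotopy of Lemma~\ref{lem:K}(i) with $q$ gives a homotopy in $Y$ from $\tau|_W$ to $r\circ\psi$. The latter map is homotopic to $\psi$ in $W$.
\end{proof}

Let $Z$ be the space obtained by gluing the mapping cylinder of $p\colon K\to\TT$ to $E$ along $K=K\times\{0\}\subset E$.
The maps $(x,\theta)\mapsto p(x)$ and $\chi$ both equal $p$ on $K$.
Each of them therefore extends to a map $Z\to\TT$, by the projection of the cylinder onto its base.
Let $Z_p$ and $Z_\chi$ be the coverings of $Z$ pulled back from $\RR\to\TT$ by these two maps.

In both coverings the cylinder lifts to the mapping cylinder of $\tilde p\colon\tilde K\to\RR$.
Collapsing its contractible base $\RR$ to a point gives homotopy equivalences of CW complexes
\begin{equation}\label{eq:covers}
Z_p\simeq\tilde E\cup\Cone(\tilde K),\qquad Z_\chi\simeq\hat E\cup\Cone(\tilde K),
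\end{equation}
where $\tilde E:=\{(y,\theta)\mid y\in\tilde K,\ \theta\in\TT^{\sigma(y)}\}$.

\begin{lem}\label{lem:Z}
The space $Z$ is aspherical.
\end{lem}
\begin{proof}
Let $\Lambda$ be the interval $[0,1]$ with a circle attached at $1$, and take $0\in[0,1]$ as its base point.
Consider the families of points of $\Lambda$, indexed by the vertices of $\tilde K$, such that the indices of the entries different from the base point form a simplex or the empty set.
The families with all entries in $[0,1]$ form $\Cone(\tilde K)$. Those with some entry on the circle form $\tilde E$.
So the space of all these families is $\tilde E\cup\Cone(\tilde K)$.

Collapsing $[0,1]$ is a pointed homotopy equivalence $\Lambda\to\TT$.
Applied in each coordinate, it gives a homotopy equivalence from this space to the Salvetti complex of the flag complex $\tilde K$.
By \eqref{eq:covers}, $Z_p$ is aspherical, and hence so is $Z$.
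\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:X}]
The inclusions $Y\subset\hat E$, $W_0\subset\tilde K$ and $\Cone(W_0)\subset\Cone(\tilde K)$ are homotopy equivalences, by Lemmas~\ref{lem:Ehat} and~\ref{lem:K}(ii).
By the gluing lemma, so is $X\subset\hat E\cup\Cone(\tilde K)$.
Thus $X\simeq Z_\chi$, and $X$ is aspherical by Lemma~\ref{lem:Z}.

Write the points of $\Cone(W)$ as $[x,\mu]$ with $x\in W$ and $\mu\in[0,1]$, where $\mu=0$ is the apex $o$. Put
\[
f|_Y:=\tau,\qquad f[x,\mu]:=[\psi(x),2\mu]\quad\text{for }\mu\leq\tfrac12 .
\]
By Lemma~\ref{lem:Ehat}, $f$ extends over $\{\frac12\leq\mu\leq1\}$ with values in $Y$. By relative simplicial approximation the extension may be taken PL.
Outside $Y\cup\{o\}$ the coordinate $\mu$ doubles at each step until the orbit enters $Y$, where it stays.
So all nonwandering points lie in $Y\cup\{o\}$, and $h(f)=h(\tau)=0$.

We have $f^{-1}(o)=\{o\}$, and $Y$ is a deformation retract of $X\setminus\{o\}$. By excision,
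\[
H_2(X,Y)\cong H_2(X,X\setminus\{o\})\cong H_1(W),
\]
and under this isomorphism $f_*$ becomes $\psi_*$. This endomorphism is the homological index map of the repeller $\{o\}$ in Conley's theory.
It has the eigenvalue $\phi$.
The sequence
\[
H_2(X)\longrightarrow H_2(X,Y)\longrightarrow H_1(Y)
\]
is exact, and $\phi$ is not an eigenvalue on $H_1(Y)$ by Proposition~\ref{prop:tau}. Hence it is an eigenvalue on $H_2(X)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Collapsing in the universal cover}\label{sec:collapse}

The following property of $X$ is what will force the universal cover of our $4$-manifold to be Euclidean.

\begin{thm}\label{thm:thin}
The universal cover of $X$ is thin.
\end{thm}

The proof is given at the end of the section.
A covering map sends unbordered subpolyhedra to unbordered subpolyhedra, so it suffices to find one thin covering of $X$.

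Let $A$ be the right-angled Artin group of $\tilde K$, and let $\kappa\colon A\to\ZZ$ send every generator to $1$.
Let $E^*$ be the space of triples $(g,y,\theta)$ with $g\in A$, $y\in\tilde K$ and $\theta\in\RR^{\sigma(y)}$, subject to the identifications
\[
(gv,y,\theta)\sim(g,y,\theta+e_v)\quad\text{for }v\in\sigma(y).
\]
This is the covering of $\tilde E$ induced from the universal cover of the Salvetti complex. In particular it covers $E$.
The function $\kappa(g)+\tilde p(y)+\sum_v\theta_v$ is a real-valued lift of $\chi$ to $E^*$.
Its zero set $Y^*$ is open and closed in the preimage of $Y$, so it is a covering of $Y$.
The preimage of $W$ in $Y^*$ is the disjoint union of the copies
\[
W^g:=\{g\}\times W_{-\kappa(g)}\times\{0\},\qquad g\in A.
\]
Hence $X^*:=Y^*\cup\bigcup_g\Cone(W^g)$ is a covering of $X$.

Besides the cones, $X^*$ is made of pieces of three kinds.
\begin{itemize}
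\item[(a)] \emph{Panels.} For $g\in A$ and a vertex $v$ of $\tilde K$, set
\[
P(g,v):=\{(g,\,y,\,-(\kappa(g)+\tilde p(y))e_v)\mid y\in D_v\}.
\]
This is a copy of $D_v$, and it depends only on $v$ and the coset $g\langle v\rangle$. If $\sigma(y)=\{v\}$, then each point of $Y^*$ over $y$ lies in exactly one panel.
\item[(b)] \emph{Strips.} Let $J$ be the open arc joining the midpoint of an edge $\{v,w\}$ of $\tilde K$ to the barycenter of a triangle containing that edge.
Over $J$ lie disjoint strips $J\times\RR$, one for each coset $g\langle v,w\rangle$.
The panels attached to this strip are $P(gw^k,v)$, along $\theta_w=k$, and $P(gv^k,w)$, along $\theta_v=k$, where $k\in\ZZ$.
Each of them meets every line $\{y\}\times\RR$ exactly once.
No cone meets a strip, since $W$ lies in the $1$-skeleton of $K$.
\item[(c)] \emph{Planes.} Over the barycenters of the triangles of $\tilde K$ lie disjoint copies of $\RR^2$.
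\end{itemize}
These pieces are lifts of finitely many subsets of $X$. Triangulate $X^*$ so that the closures of all pieces are subcomplexes and the projection $Y^*\to\tilde K$ is linear on simplices.

\begin{lem}\label{lem:strip}
Let $C\subset X^*$ be unbordered and let $J\times\RR$ be a strip. For all but finitely many $y\in J$ the following holds.
If $C$ meets $\{y\}\times\RR$, then at least two of the panels attached to the strip lie in $C$ near their points over $y$.
\end{lem}
\begin{proof}
The set $C$ is a finite subcomplex. Exclude the projections of its vertices.
Then $C\cap(\{y\}\times\RR)$ is a finite union of disjoint compact intervals, and their endpoints are interior points of edges of $C$.
Each such edge lies in at least two triangles of $C$.
At an endpoint of a nondegenerate interval exactly one of them is in the strip, so another is in a panel. The two endpoints give different panels.
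At a degenerate interval none of them is in the strip, and again we get two panels.
\end{proof}

\begin{lem}\label{lem:relative}
Let $\sigma$ be a simplex of $\tilde K$ or the empty set, and let $B:=\bigcup_{v\in\sigma}D_v$.
Let $C'$ be a compact subpolyhedron of $L:=\tilde K\cup\Cone(W_n)$ which is a union of triangles.
If all free edges of $C'$ lie in $B$, then $C'\subset B$.
\end{lem}
\begin{proof}
Lift the coarse triangulation to $\tilde K$ and extend it conically to $L$.
Let $\Delta$ be a coarse triangle of $\tilde K$.
The set $\sigma\cap\Delta$ is empty or a simplex of the barycentric subdivision of $\Delta$, and $B\cap\Delta$ is its regular neighborhood in $\Delta$.
So $B\cap\Delta$ is either empty, or a disk which meets $\partial\Delta$ in one arc or not at all.
Therefore $\mathring\Delta\setminus B$ is nonempty and connected. The same is true for the triangles of the cone, whose interiors miss $B$.
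Also, every coarse edge has an endpoint outside $B$, because $\sigma$ contains at most one coarse vertex.

Each set $\mathring\Delta\setminus B$ is contained in $C'$ or disjoint from it.
Let $C''$ be the union of the finitely many coarse triangles for which it is contained in $C'$. Then $C''\setminus B=C'\setminus B$.
Every coarse edge has a subarc outside $B$, so $C''$ has no free edge.
By Lemma~\ref{lem:K}(iii), $C''$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Suppose that $C\subset X^*$ is unbordered.
Call a cone or a panel \emph{used} if it contains a triangle of $C$.
If none is used, then by Lemma~\ref{lem:strip} no strip contains the interior of a triangle of $C$. Then $C$ lies in the disjoint planes, and it has a free edge.
So some cone or panel is used.

Label $\Cone(W^g)$ by $g$, and label $P(g,v)$ by the shortest element of $g\langle v\rangle$.
By \eqref{eq:length} this element is unique, and it equals $g$ if and only if $v\notin\Last(g)$.
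Among the labels of used pieces choose one, $g$, of maximal length. Set
\[
\sigma:=\Last(g),\qquad B:=\bigcup_{v\in\sigma}D_v,\qquad L:=\tilde K\cup\Cone(W_{-\kappa(g)}).
\]
The pieces labelled $g$ are $\Cone(W^g)$ and the panels $P(g,v)$ with $v\notin\sigma$.
They project homeomorphically onto the cone of $L$ and onto the corresponding bins $D_v$.
Let $C'\subset L$ be the union of the projections of the triangles of $C$ in these pieces. Then $C'\not\subset B$.
We show that all free edges of $C'$ lie in $B$, which contradicts Lemma~\ref{lem:relative}.

Otherwise there are infinitely many points $y\notin B$ interior to a free edge of $C'$. After discarding finitely many of them, three cases remain.

If $y$ lies in the cone but not in its base, then $C'$ near $y$ is a copy of $C$ near the corresponding point of $\Cone(W^g)$. This is impossible, since $C$ has no free edge.

Suppose that $\sigma(y)=\{v\}$, so that $v\notin\sigma$.
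The only other pieces that can pass through the point of $P(g,v)$ over $y$ are the cones labelled $gv^k$.
By \eqref{eq:length} and the choice of $g$, those with $k\neq0$ are not used.
The one with $k=0$ passes through this point exactly when $y\in W_{-\kappa(g)}$.
Again $C'$ near $y$ is a copy of $C$ near this point, which is impossible.

Finally, suppose that $\sigma(y)=\{v,w\}$, and that $y$ lies on an arc $J$ as in (b) and is not one of the points excluded in Lemma~\ref{lem:strip}. Here $v,w\notin\sigma$.
Near $y$ the space $L$ is a plane, divided by $J$ into a part of $D_v$ and a part of $D_w$.
As $y$ lies on a free edge of $C'$, exactly one of $P(g,v)$ and $P(g,w)$ lies in $C$ near its point over $y$.
By Lemma~\ref{lem:strip}, some panel $P(gw^k,v)$ or $P(gv^k,w)$ with $k\neq0$ is used.
By \eqref{eq:length} its label has length $|g|+|k|$, contrary to the choice of $g$.
\end{proof}

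%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Thickening to a manifold covered by $\RR^4$}\label{sec:thick}

\begin{thm}\label{thm:R4}
Let $X$ be any compact connected aspherical polyhedron of dimension two whose universal cover $\tilde X$ is thin.
Then $X$ is a PL retract of a closed PL $4$-manifold whose universal cover is homeomorphic to $\RR^4$.
\end{thm}
\begin{proof}
Triangulate $X$ and map it to $\RR^4$, linearly on simplices, with the vertices in general position.
The only singularities are finitely many transverse double points between interiors of triangles.
Near each of them a regular neighborhood of the image is a plumbing of neighborhoods of the two sheets.
Undoing these plumbings gives a PL $4$-manifold containing $X$ in its interior.
Triangulate it with $X$ as a subcomplex, and let $N$ be the second derived neighborhood of $X$.
Then $N$ is aspherical and has a PL retraction onto $X$.
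Let $M$ be the closed manifold obtained from $N$ by Theorem~\ref{thm:davis}. It has a PL retraction onto $X$, and it remains to identify $\tilde M$.

By a \emph{handlebody} we mean a $4$-ball with finitely many $1$-handles, or equivalently a $4$-dimensional regular neighborhood of a finite connected graph.
The manifold $\tilde N$ is exhausted by the second derived neighborhoods $N(X_0)$ of the finite connected subcomplexes $X_0\subset\tilde X$.
Since $\tilde X$ is thin, each $X_0$ collapses to a graph. Hence each $N(X_0)$ is a handlebody.

Let $C\subset\tilde M$ be compact. By Theorem~\ref{thm:davis} it lies in finitely many chambers $\{w\}\times\tilde N$, where $w$ belongs to a right-angled Coxeter group.
Enlarge this finite set of elements so that with each $w$ it contains $wv$ for all $v\in\Last(w)$.
List it as $w_1=1,w_2,\dots,w_m$ in order of nondecreasing length.
For $j>1$, the $j$th chamber meets the union of the earlier ones exactly in $\{w_j\}\times B_j$, where
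\[
B_j:=\bigcup_{v\in\Last(w_j)}D_v\subset\partial\tilde N.
\]
Indeed, each $w_jv$ with $v\in\Last(w_j)$ occurs earlier in the list. On the other hand, if $x\notin B_j$, then by \eqref{eq:length} every other chamber containing $(w_j,x)$ has an index longer than $w_j$.
The set $B_j$ is a regular neighborhood of a simplex in the $3$-manifold $\partial\tilde N$, so it is a PL $3$-ball.

Choose $X_0$ so large that $N(X_0)$ contains a neighborhood of every $B_j$, and that $C$ lies in
\[
P:=\bigcup_{j=1}^m\{w_j\}\times N(X_0).
\]
Then $P$ is an iterated boundary connected sum of handlebodies. So it is a handlebody, and thus a regular neighborhood in $\tilde M$ of a finite graph $\Gamma$.

Since $\tilde M$ is simply connected, the inclusion of $\Gamma$ is homotopic to an embedding into the interior of a PL ball.
In dimension four, homotopic PL embeddings of a graph are ambient isotopic, by general position.
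So $\Gamma$ lies in the interior of a PL ball.
By the uniqueness of regular neighborhoods, an ambient isotopy carries $P$ into that interior.
Consequently every compact subset of $\tilde M$ lies in the interior of a PL $4$-ball.
It follows that $\tilde M$ is the union of an increasing sequence of open $4$-cells. By Brown's theorem \cite{Br}, such a union is homeomorphic to $\RR^4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:H2}}
Assume (i). Then $M$ has no summand $S^2\times S^1$.
Let $N_1,\dots,N_k$ be its aspherical summands, and let $\pi_i\colon M\to N_i$ be the maps collapsing the other summands.
The remaining summands are rational homology spheres, so the maps $\pi_{i*}$ give an isomorphism $H_2(M)\cong\bigoplus_iH_2(N_i)$.
Triangulate each $N_i$. Then $|\xi|:=\sum_i|\pi_{i*}\xi|$ is a norm on $H_2(M)$.

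Let $f\colon M\to M$ be continuous, and let $\mathcal N\subset H_2(M)$ be the subspace on which the Gromov seminorm vanishes.
It is invariant under $f_*$.
On $H_2(M)/\mathcal N$ the seminorm is a norm which $f_*$ does not increase. So the eigenvalues of $f_*$ on this quotient have modulus at most one.

Embedded spheres are null-homologous by (i). By Theorem~\ref{thm:TG}, $\mathcal N$ is therefore spanned by classes $\xi=\gamma_*[\TT^2]$ with $\gamma\colon\TT^2\to M$.
For such a class, let $\tilde\gamma\colon\RR^2\to\tilde M$ be a lift and put $C:=\tilde\gamma([0,1]^2)$.
Theorem~\ref{thm:torus}, applied to the maps $\pi_i\circ f^n\circ\gamma$, gives
\[
|f^n_*\xi|\leq4\sum_{i=1}^k\beta\bigl(\tilde\pi_i\tilde f^n(C)\bigr).
\]
By Proposition~\ref{prop:sample}, $\limsup_n|f_*^n\xi|^{1/n}\leq e^{h(f)}$.
Hence the spectral radius of $f_*$ on $\mathcal N$ is at most $e^{h(f)}$. This proves (ii).

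Conversely, suppose that $M$ contains a nonseparating sphere.
Then $M$ has a summand $S^2\times S^1$. Collapsing the other summands and projecting onto the first factor, we obtain a retraction of $M$ onto a $2$-sphere.
Proposition~\ref{prop:retract}, applied to the map \eqref{eq:sphere}, gives a self-map of $M$ with zero entropy and $\rho_2\geq2$. So (ii) fails.

Finally, let $f$ be of class $C^1$. Then $\rho_1(f)\leq e^{h(f)}$ by \cite{Ma}, and $\rho_3(f)=|\deg f|\leq e^{h(f)}$ by \cite{MiP1}.
Together with (ii) this gives \eqref{eq:EC}.
\qed

\subsection{Proof of Theorem \ref{thm:three}}
Assume first that $M$ is closed and orientable.
Since $\pi_2(M)=0$, every embedded sphere is null-homologous and hence separates.
The inequality $\rho_k(f)\leq e^{h(f)}$ is trivial for $k=0$. It is Manning's theorem for $k=1$, and Theorem~\ref{thm:H2} for $k=2$.
For $k=3$ it is Proposition~\ref{prop:degree}, because $\pi_1(M)$ is residually finite.

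Next let $M$ be closed and nonorientable.
The intersection of all subgroups of index at most two in $\pi_1(M)$ defines a finite orientable covering $M'\to M$.
Every endomorphism maps this subgroup into itself, so $f$ lifts to a map $f'\colon M'\to M'$.
The covering has finite fibers and is surjective in real homology. Hence
\[
h(f)=h(f')\geq\log\rho(f')\geq\log\rho(f).
\]

If $M$ has nonempty boundary, then by Theorem~\ref{thm:davis} it is a retract of a closed aspherical $3$-manifold. The assertion follows from the closed case and Proposition~\ref{prop:retract}.
\qed

\subsection{Proof of Theorem \ref{thm:four}}
Theorem~\ref{thm:X} provides a compact aspherical polyhedron $X$ of dimension two and a PL self-map of $X$ with zero entropy and $\rho_2\geq\phi$.
By Theorems~\ref{thm:thin} and~\ref{thm:R4}, $X$ is a PL retract of a closed PL $4$-manifold $M$ whose universal cover is homeomorphic to $\RR^4$.
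Like every PL $4$-manifold, $M$ has a compatible smooth structure.
By Proposition~\ref{prop:retract}, the retraction followed by the map of $X$ is a PL self-map of $M$ with zero entropy and $\rho_2\geq\phi$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
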